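\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem}

\newcommand{\bp}{{\mathbb P}}
\newcommand{\fp}{{\mathbb F}_p}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\bx}{{\mathcal X}}
\newcommand{\cm}{{\mathcal M}}
\newcommand{\co}{{\mathcal O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\var}{Var}

\begin{document}

\title{The Hodge bundle of Calabi--Yau varieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Hodge line bundle is ample on moduli spaces of smooth polarized varieties with torsion canonical bundle, in every dimension and every positive characteristic. It is semi-ample on any family with $F$-pure fibres. As applications, we obtain a finiteness theorem for polarizations and a case of Iitaka's conjecture.
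\end{abstract}

\section*{Introduction}

Let $f:\bx\to S$ be a family of varieties with trivial canonical bundle. Its \emph{Hodge bundle} is the line bundle $\lambda=f_*\omega_{\bx/S}$. Over the complex numbers, $\lambda$ is positive by the work of Griffiths~\cite{griffiths}. Viehweg~\cite{viehweg} proved that it is ample on the moduli space of polarized manifolds of this kind, and Bakker, Filipazzi, Mauri and Tsimerman~\cite{bfmt} proved that it remains semi-ample across degenerations.

In characteristic $p$, ampleness is known for abelian varieties, by Moret-Bailly~\cite{mb} and Faltings and Chai~\cite{fc}. It is also known for K3 surfaces, where it is deduced from the abelian case by the Kuga--Satake construction \cite{maulik,madapusi,kmp}. That construction has no counterpart for general Calabi--Yau threefolds, which may moreover be unirational or fail to lift to characteristic zero. In arbitrary dimension, Patakfalvi~\cite{patakfalvi} proved that $\lambda$ is nef on complete families with $F$-pure fibres. The Hasse invariant is a section of $\lambda^{p-1}$, but it vanishes at every fibre which is not Frobenius split.

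Here we settle the ampleness problem in characteristic $p$, with no hypothesis on ordinarity, liftability or the size of $p$. The terms are explained below; smooth varieties satisfy both of the conditions on singularities.

\begin{mainthm}
\begin{enumerate}
\item[(i)] The Hodge bundle of a Calabi--Yau family with $F$-pure fibres is semi-ample.
\item[(ii)] Let $\cm$ be an open substack of finite type of the moduli stack of polarized, strongly $F$-regular Calabi--Yau varieties over $\fp$. Then $\cm$ has a coarse moduli scheme, and a power of the Hodge bundle descends to an ample line bundle on it.
\end{enumerate}
\end{mainthm}

The Hasse invariant records the action of the Cartier operator on a volume form. We let the operator act on volume forms twisted by a polarization. The result is a tensor with values in a power of $\lambda$, and the main point is that this tensor is stable in the sense of invariant theory. Its invariants supply the sections we need.

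Section 1 collects the required surjectivity properties of the Cartier operator. Section 2 constructs the tensor and proves (i), and Section 3 proves (ii). In Section 4 we show that the sections have no poles along any degeneration. It follows that a Calabi--Yau variety has finitely many very ample classes of bounded degree up to automorphisms (Theorem~\ref{finite}), and that Iitaka's inequality holds for fibrations with an $F$-pure Calabi--Yau generic fibre (Corollary~\ref{iitaka}).

We work with substacks of finite type because we do not address boundedness in characteristic $p$. We also make no claim about ampleness over $\spec\mathbb Z$.

\medskip
\noindent\textbf{Conventions}\quad
Schemes are noetherian and defined over $\fp$, and $q=p^e$ with $e\geq1$. For a scheme or sheaf over $S$, the superscript $(q)$ denotes pullback by the $e$-th power of the Frobenius of $S$. Tensor powers of line bundles are written $L^j$. We fix an integer $m\geq1$, which may be divisible by $p$.

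A \emph{Calabi--Yau family} is a flat projective morphism $f:\bx\to S$ whose geometric fibres are connected, reduced and Gorenstein, and whose relative dualizing sheaf $\omega$ satisfies $\omega^m\cong f^*\lambda$ for a line bundle $\lambda$ on $S$. We call $\lambda=f_*\omega^m$ the Hodge bundle. The family is \emph{polarized} if an $f$-ample line bundle $L$ is given. Conditions on fibres always refer to geometric fibres.

\section{The trace of Frobenius}

We begin with the relative form of the Cartier operator.

\begin{theorem}[Grothendieck duality, see \cite{conrad} and {\cite[Section 2]{psz}}]
Let $\bx\to S$ be flat and of finite type, with Gorenstein fibres of pure dimension. The relative Frobenius $F^e:\bx\to\bx^{(q)}$ has a trace map $F^e_*\omega\to\omega^{(q)}$. These maps are compatible with base change, with restriction to open subsets and with composition.
\end{theorem}

If $N$ is a line bundle on $\bx$, then $F^{e*}N^{(q)}=N^q$. Suppose that $f$ is projective and that $\omega\otimes N$ has no higher cohomology on the fibres. Twisting and pushing forward, we obtain an $\co_S$-linear map
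\[
\tr_q: f_*(\omega\otimes N^q)\longrightarrow \bigl(f_*(\omega\otimes N)\bigr)^{(q)}.
\]
For a single fibre $X$ over an algebraically closed field, we identify $X^{(q)}$ with $X$ and regard $\tr_q$ as semilinear.

Since $\omega$ is invertible, the usual definitions of $F$-singularities take the following form. The scheme $X$ is \emph{$F$-pure} if $F_*\omega\to\omega$ is a surjection of sheaves. It is \emph{strongly $F$-regular} if it is integral and, for each nonzero section $g$ of a line bundle $N_0$, the composite
\begin{equation}\label{sfr}
F^e_*(\omega\otimes N_0^{-1})\stackrel{g}{\longrightarrow}F^e_*\omega\longrightarrow\omega
\end{equation}
is a surjection of sheaves for some $e$. Smooth varieties are strongly $F$-regular, strongly $F$-regular varieties are normal and $F$-pure, and normal crossing varieties are $F$-pure. Both conditions are local. In particular, neither asks for a global splitting of Frobenius.

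The next lemma is standard; arguments of this kind are used systematically in~\cite{patakfalvi}.

\begin{lemma}\label{level}
Let $(\bx,L)\to S$ be a polarized Calabi--Yau family with $F$-pure fibres. If $\ell$ is large and $A=L^\ell$, then the following hold on every fibre, for all $N=A^j\otimes\omega^i$ with $j\geq1$ and $i\in\mathbb Z$.
\begin{enumerate}
\item[(a)] $A$ is very ample, and $N$ has no higher cohomology.
\item[(b)] The product map $H^0(A)\otimes H^0(N)\to H^0(A\otimes N)$ is surjective.
\item[(c)] The map $\tr_q:H^0(\omega\otimes N^q)\to H^0(\omega\otimes N)$ is surjective for every $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the class of $i$ modulo $m$ matters. So (a) and (b) follow from Serre vanishing, applied on $\bx$ and to the ideal of the diagonal in $\bx\times_S\bx$.

The map $F_*\omega\to\omega^{(p)}$ is surjective on fibres, hence surjective. Its kernel $\mathcal B$ is therefore flat over $S$ and commutes with base change. For large $\ell$, all the sheaves $\mathcal B\otimes N^{(p)}$ have no higher cohomology on fibres. This gives (c) for $q=p$. Since $N^p$ has the same form as $N$, the general case follows by composition.
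\end{proof}

Fix such an $A$. When the fibres are strongly $F$-regular, the trace stays surjective on the multiples of any section of bounded degree.

\begin{propos}\label{multiples}
Assume that the fibres are strongly $F$-regular, and fix $j_0\geq1$. For all sufficiently large $q$, the following holds on every fibre. If $N=A\otimes\omega^i$ and $N_0=A^j\otimes\omega^a$ with $1\leq j\leq j_0$, and if $0\neq g\in H^0(N_0)$, then
\begin{equation}\label{onto}
\tr_q\bigl(g\cdot H^0(\omega\otimes N^q\otimes N_0^{-1})\bigr)=H^0(\omega\otimes N).
\end{equation}
\end{propos}

\begin{proof}
We may fix $i$, $j$ and $a$, and we only consider $q>j_0$. First fix also the fibre and $g$. Choose $q_1=p^{e_1}$ for which (\ref{sfr}) is surjective, and twist that map by $N^{q_2}$, where $q_2$ is a large power of $p$. Serre vanishing for its kernel gives
\[
\tr_{q_1}\bigl(g\cdot H^0(\omega\otimes N^{q_1q_2}\otimes N_0^{-1})\bigr)=H^0(\omega\otimes N^{q_2}).
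\]
Applying $\tr_{q_2}$ and Lemma~\ref{level}(c), we get (\ref{onto}) for $q=q_1q_2$.

Next, (\ref{onto}) for $q$ implies (\ref{onto}) for $pq$. Indeed, put $N'=N^q\otimes N_0^{-1}$. Then
\[
\tr_p\bigl(g^p\cdot H^0(\omega\otimes N'^p)\bigr)=g\cdot\tr_p H^0(\omega\otimes N'^p)=g\cdot H^0(\omega\otimes N'),
\]
and a multiple of $g^p$ is a multiple of $g$.

Finally, the fibre and the line spanned by $g$ determine a geometric point of the bundle of lines in $f_*N_0$. On this noetherian scheme, (\ref{onto}) says that a map of vector bundles is surjective, so it defines an open subset $U_q$. We have shown that the sets $U_q$ increase and cover. Hence $U_q$ is the whole scheme for large $q$.
\end{proof}

\section{The Cartier tensor}\label{tensor}

Keep the notation of Lemma~\ref{level}, and assume that $S$ is connected. For $0\leq i<m$, let
\[
V_i=f_*(A\otimes\omega^i),
\]
and let $E_i$ be an $\fp$-vector space whose dimension is the rank of $V_i$. Grade $E=\bigoplus E_i$ by placing $E_i$ in degree $i$, and write $(S^qE)_d$ for the part of degree $d$ of the symmetric power. Put
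\[
W=\bigoplus_{i,\,d}\Hom\bigl((S^qE)_d,\,E_i^{(q)}\bigr),\qquad G=\Bigl(\prod_i GL(E_i)\Bigr)\Big/\gm ,
\]
where the sum is over the pairs with $d\equiv1+q(i-1)\pmod m$, and $\gm$ is the subgroup of common scalars. Here $E_i^{(q)}$ is the Frobenius twist of the standard representation. A scalar acts by its $q$-th power on both $S^qE$ and $E_i^{(q)}$, so $W$ is a representation of the reductive group $G$.

Locally on $S$, choose a generator $\sigma$ of $\lambda$ and isomorphisms $V_i\cong E_i\otimes\co_S$. An element $x\in(S^qE)_d$ then gives a section of $A^q\otimes\omega^d$. For $(i,d)$ as above,
\[
x\cdot\sigma^{(1+q(i-1)-d)/m}\quad\text{is a section of}\quad\omega\otimes(A\otimes\omega^{i-1})^q.
\]
Its image under $\tr_q$ lies in $V_i^{(q)}$. We denote this image by $T_i(x)$, and let $T_i$ be zero in the remaining degrees $d$. The maps $T_i$ form a point $T\in W(S)$, which we call the \emph{Cartier tensor}. Its formation commutes with base change. For $m=1$, it is simply the composite
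\[
S^qV_0\otimes\lambda\longrightarrow f_*(\omega\otimes A^q)\stackrel{\tr_q}{\longrightarrow}V_0^{(q)}\otimes\lambda^q.
\]

\begin{lemma}\label{sections}
Let $P$ be a $G$-invariant polynomial on $W$, homogeneous of degree $rm$. Then
\[
s_P=P(T)\,\sigma^{r(q-1)}
\]
is independent of the choices, and so defines a global section of $\lambda^{r(q-1)}$. It is compatible with base change.
\end{lemma}

\begin{proof}
A change of bases acts on $T$ through $G$. Replacing $\sigma$ by $u\sigma$ multiplies the $(i,d)$-component of $T$ by
\begin{equation}\label{scaling}
u^{(1-q+qi-d)/m}.
\end{equation}
After a finite flat base change we may write $u=z^m$. Then (\ref{scaling}) is $z^{1-q}\cdot z^{qi-d}$, and the second factor is the action of the element of $G$ which multiplies each $E_i$ by $z^i$. Hence $P(T)$ is multiplied by $z^{(1-q)rm}=u^{-r(q-1)}$.
\end{proof}

We use geometric invariant theory as in \cite{git}; for its validity in characteristic $p$, see the appendices to Chapters 1 and 2 there.

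\begin{theorem}\label{stable}
Let $T$ be the Cartier tensor of a fibre $X$.
\begin{enumerate}
\item[(i)] If $X$ is $F$-pure, then $[T]\in\bp(W)$ is $G$-semistable.
\item[(ii)] If $X$ is strongly $F$-regular and $q$ is as in Proposition~\ref{multiples}, then $[T]$ is $G$-stable, with finite stabilizer.
\end{enumerate}
\end{theorem}

\begin{proof}
A one-parameter subgroup of $G$ is given by a homogeneous basis $v_1,\dots,v_N$ of $E$, over the ground field of $X$, together with weights $w_1\leq\dots\leq w_N$. It is nontrivial exactly when $w_1<w_N$. For a monomial $x=v_{a_1}\cdots v_{a_q}$, the matrix unit $x\mapsto v_b^{(q)}$ has weight
\[
qw_b-(w_{a_1}+\dots+w_{a_q}).
\]
By the Hilbert--Mumford criterion, we must find a nonzero entry of $T$ whose weight is nonpositive in case (i), and negative in case (ii).

Let $v_1\in E_i$. By Lemma~\ref{level}(b) and (c), the map $T_i$ is surjective. So $v_1^{(q)}$ occurs in $T_i(x)$ for some monomial $x$. This entry has weight at most zero, because $w_1$ is the least weight. This proves (i).

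For (ii), apply Proposition~\ref{multiples} with $g=v_N$. Together with Lemma~\ref{level}(b), it shows that $T_i$ is already surjective on $v_N\cdot S^{q-1}E$. We can therefore choose $x$ divisible by $v_N$. The weight of the entry is then at most $w_1-w_N<0$.
\end{proof}

\begin{corollary}\label{semiample}
The Hodge bundle of a Calabi--Yau family with $F$-pure fibres is semi-ample.
\end{corollary}

\begin{proof}
Choose a polarization, and work on each connected component of $S$. The ring of invariants is finitely generated. Hence there are invariants $P_0,\dots,P_t$ over $\fp$, all of one degree $rm>0$, whose common zeros are the unstable points. By Theorem~\ref{stable}(i), the sections $s_{P_0},\dots,s_{P_t}$ generate $\lambda^{r(q-1)}$.
\end{proof}

Some condition on singularities is necessary. Raynaud's quasi-elliptic surfaces~\cite{raynaud} are families of cuspidal cubics whose Hodge bundle has negative degree.

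The proof of Theorem~\ref{stable} resembles the proof that endomorphisms of projective space are stable under conjugation, due to Petsche, Szpiro and Tepper~\cite{pst} and to Levy~\cite{levy}. In both cases one vector space appears in the source and in the target of a nondegenerate map, so it suffices to look at an extreme weight.

\section{The moduli stack}\label{moduli}

Consider polarized Calabi--Yau families with strongly $F$-regular fibres. Two polarizations are identified if they give the same section of the relative Picard scheme, so that scalars acting on $L$ do not count as automorphisms. Strong $F$-regularity is an open condition in proper flat Gorenstein families~\cite{psz}. Since the fibres are integral, the relative Picard scheme is separated, and the condition on $\omega^m$ is represented by a closed subscheme of the base. These families therefore define an algebraic stack, locally of finite type over $\fp$. Let $\cm$ be an open substack of finite type.

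\begin{theorem}\label{ample}
The stack $\cm$ is separated and has a coarse moduli scheme $M$. A power of $\lambda$ descends to an ample line bundle on $M$.
\end{theorem}

We may assume that $\cm$ is connected. Choose $\ell$ as in Lemma~\ref{level} for a family over a smooth cover of $\cm$.

Given a fibre $X$ and a generator $\sigma$ of $H^0(X,\omega^m)$, let
\[
\widetilde X=\spec_X\bigl(\co\oplus\omega\oplus\dots\oplus\omega^{m-1}\bigr)
\]
be the associated $\mu_m$-torsor, with multiplication defined by $\sigma$. By Lemma~\ref{level}(b), a choice of bases of the $V_i$ embeds $\widetilde X$ in the projective space with linear forms $E$. These subschemes have a fixed Hilbert polynomial, so each is determined by its equations of one fixed degree $j_0$. Choose $q$ as in Proposition~\ref{multiples} for this $j_0$.

Let $H\to\cm$ parametrize a generator $\sigma$ of $\lambda$, together with bases of the $V_i$ up to a common scalar. This is a torsor under $\Gamma=G\times\gm$. The basis of $V_0$ embeds $X$ in projective space, and so maps $H$ to a Hilbert scheme. The remaining data are an $\ell$-th root of $\co(1)$ in the Picard scheme, the generator $\sigma$, and the other bases. Thus $H$ is a separated algebraic space of finite type. The Cartier tensor is a morphism
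\[
\tau:H\longrightarrow W.
\]
It is $\Gamma$-equivariant when $\gm$ acts on $W$ by (\ref{scaling}).

\begin{lemma}\label{torelli}
The morphism $\tau$ is quasi-finite.
\end{lemma}

\begin{proof}
Let $T$ be the image of a geometric point of $H$, and let $g\in S^{j_0}E$ be homogeneous for the grading modulo $m$. If $g$ vanishes on $\widetilde X$, then $T$ kills $g\cdot S^{q-j_0}E$. If it does not, then $g$ is a nonzero section of some $A^{j_0}\otimes\omega^a$. In that case $T$ does not kill $g\cdot S^{q-j_0}E$, by Proposition~\ref{multiples} and Lemma~\ref{level}(b).

The ideal of $\widetilde X$ is homogeneous for this grading. Hence $T$ determines the embedded scheme $\widetilde X$ with its $\mu_m$-action. This in turn determines $X$ and $A$. It also determines $\sigma$ and the bases, up to an automorphism $z$ of the line bundle $\omega$. Such an automorphism is a scalar; it multiplies $\sigma$ by $z^m$ and the basis of $V_i$ by $z^i$. By (\ref{scaling}), it multiplies $T$ by $z^{1-q}$. Since $T\neq0$, there are finitely many possibilities for $z$.

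Finally, $A$ determines $L$ up to $\ell$-torsion in the Picard group. This torsion is finite because $X$ is normal and projective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ample}]
By Lemma~\ref{torelli} and Zariski's Main Theorem, $H$ is a scheme and $\tau$ is quasi-affine.

On $H$, the bundle $\lambda$ is trivialized by $\sigma$, and its linearization is given by a character of the factor $\gm$ of $\Gamma$. Linearize the trivial bundle on $W$ by the same character. By the proof of Lemma~\ref{sections}, the $G$-invariants of degree $rm$ are invariant sections of the $r(q-1)$-th power of this bundle. The same proof shows that the $\Gamma$-orbits in $W\setminus\{0\}$ are the preimages of the $G$-orbits in $\bp(W)$. Hence a vector over a $G$-stable point is $\Gamma$-stable, with finite stabilizer.

By Theorem~\ref{stable}(ii), the image of $\tau$ consists of such vectors. The preimage of a stable point under an equivariant quasi-affine morphism is stable \cite[Proposition 1.18]{git}. So every point of $H$ is stable with respect to $\lambda$.

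By \cite[Theorem 1.10 and Corollary 2.5]{git}, the action of $\Gamma$ on $H$ is proper, it has a geometric quotient $M$, and a power of $\lambda$ descends to an ample bundle on $M$. Thus $\cm=[H/\Gamma]$ is separated, and $M$ is its coarse moduli space (see also \cite{alper}).
\end{proof}

Stable orbits are separated by invariants, so Lemma~\ref{torelli} gives a little more. If $P_0,\dots,P_t$ are invariants of degree $rm$ which embed $\bp(W)/\!/G$, then
\begin{equation}\label{period}
(s_{P_0}:\dots:s_{P_t}):M\longrightarrow\bp^t\quad\text{is a quasi-finite morphism.}
\end{equation}

\begin{corollary}\label{families}
Let $S$ be separated and of finite type over an algebraically closed field. Consider a polarized Calabi--Yau family over $S$ with strongly $F$-regular fibres. If each polarized variety occurs only finitely often as a fibre, then $\lambda$ is ample on $S$. In particular, $\deg\lambda>0$ for a non-isotrivial family over an integral complete curve.
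\end{corollary}

\begin{proof}
The classifying map to the coarse space is quasi-finite and separated, hence quasi-affine. The pullback of an ample bundle by such a map is ample.
\end{proof}

Suppose now that $m=1$ and that the fibres are smooth of dimension $n\geq2$, with $H^i(\co)=0$ for $0<i<n$. The Artin--Mazur functor of the family is then a one-dimensional formal group over $S$ with Lie algebra $\lambda^{-1}$ \cite{am,stienstra}. Its height stratifies $S$, as studied by van der Geer and Katsura~\cite{gk}.

\begin{corollary}
In the situation of Corollary~\ref{families}, suppose that $S$ is reduced and that all fibres have the same finite height $h$. Then $S$ is quasi-affine. In particular, a family of constant finite height over an integral complete curve is isotrivial.
\end{corollary}

\begin{proof}
Multiplication by $p$ on the formal group is the $h$-th Frobenius followed by an isomorphism. The derivative of this isomorphism trivializes $\lambda^{p^h-1}$. Hence $\co_S$ is ample.
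\end{proof}

For height one, isotriviality theorems of this kind were proved by Patakfalvi and Zdanowicz~\cite{pz}.

\section{Degenerations and finiteness}

Let $K$ be the fraction field of a discrete valuation ring $O$, and let $X$ be a geometrically integral Calabi--Yau variety over $K$. By a \emph{smooth model} of $X$ we mean a smooth $O$-scheme $U$ whose special fibre is nonempty and whose generic fibre is an open subscheme of $X$. We do not require $U$ to be proper, so smooth models exist however badly $X$ degenerates.

If $X$ is polarized and geometrically $F$-pure, then Lemma~\ref{sections} gives pluricanonical forms $s_P$ on $X$. They depend on the polarization, but their poles can be controlled independently of it.

\begin{propos}\label{integral}
The forms $s_P$ extend to regular relative pluricanonical forms on every smooth model of $X$.
\end{propos}

\begin{proof}
We may assume that $O$ is complete. It is enough to check regularity at the generic point of each component of the special fibre. So we may shrink $U$ until its special fibre $U_0$ is irreducible and $L$ is trivial on $U_K$. Fix a trivialization of $L$ there. Since $U_0$ is reduced, we can multiply $\sigma$ by an element of $K^*$ so that it generates $\omega_{U/O}^m$. This does not change $s_P$.

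Let $V_i^0\subset V_i$ be the $O$-module of sections that are regular on $U$. It is the unit ball of a norm on a finite-dimensional vector space over the complete field $K$, so it is a lattice. Choose a basis $(v_b)$ of $V_i^0$. The restrictions of the $v_b$ to $U_0$ are linearly independent over the residue field, since a relation could be lifted and divided by a uniformizer. After extension of the residue field by Frobenius, the same holds for the sections $v_b^{(q)}$ on the special fibre of $U^{(q)}$.

Now let $x$ be a monomial in the chosen bases. Its product with any power of $\sigma$ is regular on $U$. The trace is defined for $U\to\spec O$, so
\[
T_i(x)=\sum_b c_b\,v_b^{(q)},\qquad c_b\in K,
\]
is regular on $U^{(q)}$. By the independence just noted, all $c_b$ lie in $O$. Thus $T\in W(O)$ and $P(T)\in O$.
\end{proof}

\begin{theorem}\label{finite}
Let $X$ be a strongly $F$-regular Calabi--Yau variety of dimension $n$, for example a smooth one, over an algebraically closed field $k$ of characteristic $p$. For each $\delta$, the numerical classes of very ample line bundles $L$ with $(L^n)\leq\delta$ form finitely many orbits under $\aut(X)$.
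\end{theorem}

\begin{proof}
Choose a finitely generated subfield $K\subset k$ over which the following are defined: $X$, a smooth point of $X$, a generator $\sigma$ of $H^0(X,\omega^m)$, and line bundles generating the group of numerical classes. Every $L$ in the statement is then numerically equivalent to a line bundle $L'$ defined over $K$.

Integral projective varieties of dimension $n$ and degree at most $\delta$ form a bounded family. So do the numerically trivial line bundles on them \cite[Expos\'e XIII]{sga6}. Hence all the pairs $(X,L')$ belong to one stack $\cm$ as in Section~\ref{moduli}. We treat its finitely many connected components separately. By (\ref{period}), it suffices to show that each $s_{P_j}$ takes only finitely many values on these pairs.

Let $B$ be a normal projective variety over $\fp$ with function field $K$. For each prime divisor $v$ of $B$, choose a smooth model $U_v$ of $X$ over $\co_{B,v}$, with irreducible special fibre. For all but finitely many $v$, we take $U_v$ from one spreading out of the smooth locus of $X$, on which $\sigma$ is a generator. For the remaining $v$, we choose a model to which the smooth $K$-point extends, and apply N\'eron's smoothening process \cite[3.1, Theorem 3]{blr}.

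Let $a_v$ be the order of $\sigma$ along the special fibre of $U_v$. Then $D=\sum a_v v$ is a Weil divisor on $B$ which does not depend on $L'$. Write $s_{P_j}=c_j\,\sigma^{r(q-1)}$ with $c_j\in K$. Proposition~\ref{integral} says that
\[
c_j\in H^0\bigl(B,\co_B(r(q-1)D)\bigr).
\]
This is a finite-dimensional vector space over $\fp$, hence a finite set.
\end{proof}

For abelian varieties, this finiteness is due to Narasimhan and Nori~\cite{nn}. For K3 surfaces in odd characteristic, it follows from the cone theorem of Lieblich and Maulik~\cite{lm}. For complex Calabi--Yau threefolds it was proved by Szendr\H{o}i~\cite{szendroi}. These results apply to all ample classes. We use very ampleness only to know that the polarized varieties are bounded.

We conclude with an application to the Kodaira dimension. If the generic fibre of a fibration $f$ over $k$ is a strongly $F$-regular Calabi--Yau variety, then a polarization of it gives a point of a coarse space $M_k$. Let $\var(f)$ be the dimension of the closure of this point.

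\begin{corollary}\label{iitaka}
Let $f:Y\to Z$ be a surjective morphism of smooth projective varieties over $k$. Assume that its geometric generic fibre is integral and $F$-pure, with torsion canonical bundle. Then
\[
\kappa(Y,\omega_{Y/Z})\geq0\qquad\text{and}\qquad\kappa(Y)\geq\kappa(Z).
\]
If that fibre is strongly $F$-regular, then $\kappa(Y,\omega_{Y/Z})\geq\var(f)$. If moreover $\kappa(Z)\geq0$, then $\kappa(Y)\geq\max\{\kappa(Z),\var(f)\}$.
\end{corollary}

\begin{proof}
The generic fibre is regular, hence Gorenstein, so for a suitable $m$ it carries the forms $s_P$. They are rational sections of powers of $\omega_{Y/Z}$. One of them is nonzero by Theorem~\ref{stable}(i). In the strongly $F$-regular case, their ratios generate a field of transcendence degree $\var(f)$, by (\ref{period}). All the assertions follow once we show that $s_P$ has no pole along a prime divisor $C\subset Y$ which does not dominate $Z$.

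The valuation $\ord_C$ restricts to a divisorial valuation of $k(Z)$. Its ring $O$ is the local ring of a prime divisor on a normal birational model $Z'\to Z$ \cite[Lemma 2.45]{km}. Near the generic point of $C$, the rational map $Y\dashrightarrow Z'$ is a flat morphism of smooth varieties. Localizing and shrinking, we get a flat Gorenstein $O$-scheme $U$ with smooth generic fibre, whose special fibre is supported on an open subset of $C$.

By the reduced fibre theorem \cite[Tag 09IL]{stacks}, there is a finite extension of $k(Z)$, with a valuation ring $O'$ over $O$, such that the normalization $\nu:U'\to U_{O'}$ is smooth over $O'$ at the generic points of its special fibre. Proposition~\ref{integral} shows that $s_P$ is regular at these points. Duality for the finite birational map $\nu$ gives an inclusion $\omega_{U'/O'}\subset\nu^*\omega_{U_{O'}/O'}$ there. Hence $s_P$ is regular along $C$ as a section of a power of $\omega_{Y/Z'}$. Since $Z$ is smooth, $K_{Z'/Z}$ is effective. So $s_P$ is also regular along $C$ as a section of the same power of $\omega_{Y/Z}$.
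\end{proof}

Earlier subadditivity theorems for such fibres, due to Patakfalvi~\cite{patakfalvi2} and Ejiri~\cite{ejiri}, assume that Frobenius acts nontrivially on their canonical or pluricanonical forms. Corollary~\ref{iitaka} also covers supersingular fibres. Without any condition on the singularities of the geometric generic fibre, subadditivity is false in characteristic $p$ \cite{cekz}.

\end{document}
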